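\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EX}{\mathbf{E}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\level}{\operatorname{level}}
\newcommand{\Scan}{\textsc{Scan}}
\newcommand{\Take}{\textsc{Take}}
\newcommand{\Rematch}{\textsc{Rematch}}

\title{Deamortization with Logarithmic Overhead, and Faster\\ Dynamic Spanner and Dynamic Maximal Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A randomized data structure has \emph{worst-case expected} update time $\alpha$ if each single update takes time at most $\alpha$ in expectation. Bernstein, Forster and Henzinger turned any such guarantee into a \emph{high-probability worst-case} bound of $O(\alpha\log^2 n)$, and applied this reduction to spanners and maximal matchings. We improve the reduction and both applications.
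\begin{enumerate}
\item We give a black-box reduction with update time $O(\alpha\log n)$. This is optimal among reductions that schedule independent copies of the data structure.
\item For every $k$, we maintain a $(2k-1)$-spanner with $O(kn^{1+1/k}\log^2 n)$ edges in high-probability worst-case time $O(k^2\log^3 n)$. The previous bound, $2^{O(k)}\log^3 n$, was exponential in $k$.
\item We maintain a maximal matching in \emph{constant} worst-case expected time, and hence in high-probability worst-case time $O(\log n)$. The previous bounds were $O(\log^3 n)$ and $O(\log^5 n)$, and constant time was known only with amortization.
\end{enumerate}
All algorithms are Las Vegas. As in the work they improve, the adversary is oblivious.
\end{abstract}

\section{Introduction}

The update time of a randomized data structure can be bounded in three ways. An \emph{amortized expected} bound controls the average over a long sequence of updates. A \emph{worst-case expected} bound controls the expected time of each update separately. A \emph{high-probability worst-case} bound says that each update meets its deadline with probability at least $1-n^{-c}$, for any desired constant $c$.

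Bernstein, Forster and Henzinger~\cite{BFH21} showed that the second guarantee implies the third at the cost of a factor $O(\log^2 n)$. They then proved worst-case expected bounds for dynamic spanner and dynamic maximal matching. To our knowledge, their three results have remained the best available for general graphs; see the recent accounts in~\cite{CP25,CKS26}. This paper improves each of them.

Throughout, the update sequence is fixed in advance (an \emph{oblivious} adversary), and queries do not modify the data structure. We use a word RAM with $\Theta(\log n)$-bit words and allow polynomial initialization time. Graphs are simple and unweighted, have $n$ vertices, and start empty. Logarithms are binary.

\paragraph{The Improved Reduction.}
The reduction of~\cite{BFH21} runs $\Theta(\log n)$ independent copies of the data structure and gives each one $\Theta(\alpha\log n)$ time per update. An example in that paper shows that a copy with its own private budget needs this much. We let all copies share a \emph{single} budget of the same size.

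\begin{theorem}\label{thm:main}
Let $A$ maintain a data structure on at most $\mathrm{poly}(n)$ items with worst-case expected update time $\alpha\ge1$. Suppose that a fresh copy can be loaded with any given set of items, either in polynomial time or by polynomially many updates. Then there is an algorithm $A'$ with the following properties.
\begin{enumerate}
\item On any update sequence, $A'$ processes each update in $O(\alpha\log n)$ time with high probability. Its amortized expected update time is $O(\alpha\log n)$.
\item $A'$ keeps $O(\log n)$ copies of the data structure. After every update it points to a copy that is up to date, and this copy answers the queries.
\end{enumerate}
\end{theorem}

A \emph{scheduling reduction} runs any number of independent copies of $A$ on the given update sequence and must have an up-to-date copy after every update. It may divide its time among the copies by any adaptive randomized rule, but it learns about a copy only by running it. On sequences of polynomial length, both our reduction and that of~\cite{BFH21} are of this kind.

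\begin{theorem}\label{thm:lower}
Let $\alpha\ge1$ be an integer and let $n\ge16$ be a power of $16$. There is an algorithm with worst-case expected update time at most $\alpha+1$ on which every scheduling reduction, with probability at least $n^{-1/2}$, spends more than $\frac14\alpha\log n$ time on one of the first $n$ updates.
\end{theorem}

So a failure probability of $n^{-2}$ per update already forces overhead $\Omega(\log n)$.

\paragraph{First Application: Dynamic Spanner.}
A $(2k-1)$-spanner is a subgraph that preserves all distances up to a factor $2k-1$. The target size is $\tilde O(n^{1+1/k})$, which is optimal up to logarithmic factors under Erd\H{o}s's girth conjecture. With amortization, update times $2^{O(k)}$ and $O(k^2\log^2n)$ were obtained in~\cite{BKS12}, and $O(k\log^2 n)$ in~\cite{FG19}. In the worst case, polynomial bounds for stretch $3$ and $5$~\cite{BK16} were followed by the bound $2^{O(k)}\log^3n$ of~\cite{BFH21}. The latter is polylogarithmic only for $k=O(\log\log n)$, while spanners of near-linear size need $k$ close to $\log n$. Algorithms with worst-case bounds against adaptive adversaries have larger stretch or polynomial update time~\cite{BBG22,BSS22,CP25}.

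\begin{theorem}\label{thm:sp-exp}
For every $k\ge1$, there is a fully dynamic Las Vegas algorithm that maintains a $(2k-1)$-spanner with $O(kn^{1+1/k}\log n)$ edges in worst-case expected update time $O(k^2\log^2n)$.
\end{theorem}

\begin{theorem}\label{thm:sp-whp}
For every $k\ge1$, there is a fully dynamic Las Vegas algorithm that maintains a $(2k-1)$-spanner with $O(kn^{1+1/k}\log^2 n)$ edges in high-probability worst-case update time $O(k^2\log^3n)$.
\end{theorem}

Taking $k$ above $\log n$ brings no gain, so these bounds are polylogarithmic over the whole range. For very small $k$ one can instead apply Theorem~\ref{thm:main} to the algorithm of~\cite{BFH21}, whose worst-case expected time is $2^{O(k)}\log n$, and obtain $2^{O(k)}\log^2n$. Thus the update time improves for every $k$.

\paragraph{Second Application: Dynamic Maximal Matching.}
Baswana, Gupta and Sen~\cite{BGS18} achieved amortized expected update time $O(\log n)$, and Solomon~\cite{Sol16} reduced this to $O(1)$. Without amortization, the bounds stated in~\cite{BFH21} are $O(\log^3n)$ in expectation and $O(\log^5n)$ with high probability. Behnezhad et al.~\cite{BDH19} maintain the \emph{random greedy} matching in worst-case expected time $O(\log^2\Delta\log^2n)$, where $\Delta$ is the maximum degree. Against adaptive adversaries only polynomial bounds are known~\cite{BBKS25,CKS26}. We maintain the random greedy matching in constant time.

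\begin{theorem}\label{thm:mm-exp}
There is a fully dynamic Las Vegas algorithm that maintains a maximal matching in worst-case expected update time $O(1)$.
\end{theorem}

\begin{theorem}\label{thm:mm-whp}
There is a fully dynamic Las Vegas algorithm that maintains a maximal matching in high-probability worst-case update time $O(\log n)$.
\end{theorem}

\begin{remark}
Theorems~\ref{thm:sp-exp}, \ref{thm:sp-whp} and~\ref{thm:mm-exp} maintain one explicit list of edges. Theorem~\ref{thm:mm-whp}, like its counterpart in~\cite{BFH21}, maintains $O(\log n)$ lists and a pointer to a correct one. The reported matching may therefore change a lot when the pointer moves.
\end{remark}

\paragraph{Discussion of Techniques and Earlier Work.}
The two-step plan, the use of independent buffered copies and the passage to unbounded update sequences come from~\cite{BFH21}. Our lower bound builds on their example. The new part of the reduction is a scheduler that charges copies for their work and lowers past prices retroactively.

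Our spanner combines a variant of the Baswana--Sen construction~\cite{BS07} with the logarithmic method~\cite{BS80}, which was applied to spanners in~\cite{BKS12}. Low-congestion embeddings have been used to limit repair work in~\cite{CKL22,KMZ24,CP25,MP25}. What we add is an expected congestion of $O(k)$ on \emph{every} edge, at stretch exactly $2k-1$.

For matching, the constant expected number of changes to the random greedy solution is known~\cite{CHK16,BDH19}. We file edges by the time at which they are eliminated, as in~\cite{BDH19}, with times rounded to levels in the spirit of~\cite{BGS18}. Our analysis shifts ranks along a path, an idea from~\cite{YYI09}, and is related to the path counting in~\cite{DMM24}. The new ingredient is that the expected number of \emph{inspected} edges decays geometrically along the path of changes.

Section~\ref{sec:red} treats the reduction, Section~\ref{sec:sp} spanners, and Section~\ref{sec:mm} matchings.

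\section{From Worst-Case Expected to High-Probability Worst-Case}\label{sec:red}

We first handle update sequences of bounded length.

\begin{theorem}\label{thm:finite}
Let $A$ have worst-case expected update time $\alpha\ge1$. Let $\ell$ and $q\ge\log\ell+1$ be integers bounded by $\mathrm{poly}(n)$. There is an algorithm that runs $q+1$ copies of $A$ and has an up-to-date copy after each of the first $\ell$ updates. It processes each of these updates in $O(\alpha q)$ time with probability at least $1-2^{-q}$, and its amortized expected update time is $O(\alpha q)$.
\end{theorem}

\paragraph{The Scheduler.}
The copies $0,1,\dots,q$ use independent randomness and read the updates $\sigma_1,\sigma_2,\dots$ in order from a common log. Copy $0$ is a reserve, and the scheduler runs only copies $1,\dots,q$. A \emph{quantum} runs one copy for $\lceil\alpha\rceil$ instructions, or until that copy finishes its current update. Let $Y_{i,s}\ge1$ be the number of quanta that copy $i$ needs for $\sigma_s$. These numbers do not depend on the schedule, they satisfy $\EX Y_{i,s}\le2$, and the sequences $(Y_{i,s})_s$ are independent for different $i$.

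Every executed quantum has a \emph{level} $j$, which may rise later, and a \emph{price} $2^{-j}$. The \emph{bill} of a copy is the total current price of its quanta. Each copy that is behind waits in one of the queues $Q_0,Q_1,\dots$. Put $B=2560q$. When $\sigma_t$ arrives, the scheduler performs \emph{step $t$}:
\begin{enumerate}
\item Each copy that was up to date joins a queue. It joins $Q_0$ if its bill is below $1$. Otherwise it joins $Q_{j+1}$, where $j$ is the level of the last quantum of step $t-1$.
\item Repeat $B$ times:
\begin{enumerate}
\item If all queues are empty, \emph{reset}: give all past quanta level $\infty$, hence price $0$, and end the step.
\item Let $j$ be minimal with $Q_j\ne\emptyset$. Raise to $j$ the level of every past quantum whose level is below $j$.
\item Execute one quantum, of level $j$, for the first copy in $Q_j$. If the copy is now up to date, it leaves the queue. If it is still behind and its bill is at least $1$, it moves to $Q_{j+1}$.
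\end{enumerate}
\end{enumerate}

Within a step, $j$ never decreases. Hence at the end of a step all its quanta have the same level, and no earlier quantum has a smaller level. Let $w(s)$ denote the current price of the quanta of step $s$. It is nondecreasing in $s$.

\begin{lemma}\label{lem:prices}
At the end of step $t$ we have $\sum_{s\le t}w(s)\le2q/B$, and every copy $i$ that is behind satisfies $\sum_{s\le t}w(s)Y_{i,s}\ge1/2$.
\end{lemma}

\begin{proof}
Whenever a copy joins $Q_j$ with $j\ge1$, three things hold: its bill is at least $1$, all levels are at least $j-1$, and it owns a quantum of level exactly $j-1$. This is clear in line~2(c). It holds in line~1 because a copy that was up to date executed a quantum in step $t-1$.

\emph{All bills stay below $2$.} Consider a quantum executed from $Q_j$. If $j=0$, or if the copy has already executed a quantum since joining $Q_j$, then its bill was below $1$, and the quantum adds at most $1$. Otherwise the quantum of level $j-1$ that it owned on joining has been raised to level $j$. This saved $2^{-j}$, which pays for the new quantum.

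Every step with $w(s)>0$ executed exactly $B$ quanta. So $B\sum_sw(s)$ is the sum of all bills, and the first claim follows.

\emph{A copy that is behind has bill at least $1/2$.} A copy leaves $Q_0$ after one quantum, and $B\ge q$, so $Q_0$ is empty at the end of the step. Thus the copy is in some $Q_j$ with $j\ge1$. Since it joined, there has been no reset and no level has been raised above $j$. Every price has therefore at most halved.

\emph{A quantum that works on $\sigma_s$ has price $w(s)$.} Suppose it is executed from $Q_j$. From the start of step $s$ until that moment, the copy is behind and its queue index never decreases. So there is no reset in this period, and all quanta executed in it have level at most $j$. Line~2(b) raises them to exactly $j$, and quanta of equal level keep equal levels afterwards.

The last fact bounds the bill of copy $i$ by $\sum_sw(s)Y_{i,s}$, which gives the second claim.
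\end{proof}

The function $w$ depends on the randomness of all copies. Because it is monotone, a union bound over its possible shapes is affordable.

\begin{lemma}\label{lem:union}
Fix $t\le\ell$. With probability at least $1-2^{-q}$, there is no nondecreasing $w\ge0$ with $\sum_{s\le t}w(s)\le2q/B$ such that $\sum_{s\le t}w(s)Y_{i,s}\ge1/2$ for all $i=1,\dots,q$.
\end{lemma}

\begin{proof}
Given such a $w$, put $v(d)=w(t+1-d)$ and $R=\lfloor\log t\rfloor\le q-1$. As $v$ is nonincreasing,
\[
\sum_{r=0}^R2^rv(2^r)\le2\sum_dv(d)\le 4q/B.
\]
Hence the integers $k_r=\lceil B2^rv(2^r)\rceil$ sum to at most $5q$. Define $v'(d)=k_r/(B2^r)$ for $2^r\le d<2^{r+1}$. Then $v'\ge v$ and $\sum_dv'(d)\le5q/B$.

There are at most $\binom{5q+R+1}{R+1}\le2^{6q}$ possible vectors $(k_0,\dots,k_R)$. Fix one. By Markov's inequality, a given copy has $\sum_{d\le t}v'(d)Y_{i,t+1-d}\ge1/2$ with probability at most $20q/B=2^{-7}$. By independence, all $q$ copies do so with probability at most $2^{-7q}$. The union bound completes the proof.
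\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
After each step we point to a scheduled copy that is up to date. If there is none, we run the reserve copy until it has caught up and point to it. By Lemmas~\ref{lem:prices} and~\ref{lem:union}, this happens with probability at most $2^{-q}$. Over the first $t$ updates, the reserve copy uses expected time $O(\alpha t)$ in total.

The quanta of a step take $O(\alpha q)$ time. It remains to do the bookkeeping in $O(q)$ time per step. A copy joins $Q_{j+1}$ only if it has executed at least $2^j$ quanta. So all finite levels and queue indices are at most $\log(B\ell)+1=O(q)$, and bills fit in $O(1)$ words. The first nonempty queue is found by a pointer that only advances during a step.

Quanta of the same finite level form a run of consecutive steps. We keep a stack with one frame per run. A frame stores the level of the run and, for each copy, its number of quanta and its bill when the run began. Any current bill can then be computed from the top frame in constant time. Each step pushes one frame, in $O(q)$ time. Line~2(b) pops the top frame as long as the frame below it has level at most $j$, and then sets the level of the top frame to $j$. A reset empties the stack. The stack has height $O(q)$, so a step performs $O(q)$ pops.
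\end{proof}

We next show that the logarithmic overhead is necessary.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $b=\frac14\log n$. The algorithm spends $\alpha$ instructions on each of the first $n/2$ updates. On update $t>n/2$ it sets $d=n-t+1$ and flips a fresh coin. With probability $1/(2bd)$ the update is \emph{long} and takes $2b\alpha d$ instructions. Otherwise it takes one instruction. The expected time is at most $\alpha+1$.

Suppose the reduction spends at most $b\alpha$ time on each of the first $n$ updates. Then at most $2b$ copies complete the first $n/2$ updates. Moreover, a copy with a long update $t$ cannot be up to date after update $n$, since only $b\alpha d$ time is available from update $t$ onwards. So one of the first $2b$ copies to complete the first half has no long update.

The coins for the second half are fresh when a copy gets there. We may therefore draw $2b$ independent coin sequences in advance and assign them to copies in order of arrival. A sequence has no long update with probability at most
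\[
\exp\Bigl(-\sum_{d=1}^{n/2}\frac1{2bd}\Bigr)\le\exp\Bigl(-\frac{\ln(n/2)}{2b}\Bigr)\le\frac12 .
\]
With probability at least $2^{-2b}=n^{-1/2}$, all $2b$ sequences have a long update, and the reduction exceeds its budget.
\end{proof}

Finally we remove the bound on the length by background rebuilding, as in~\cite{BFH21}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Split the updates into phases of length $T$, a sufficiently large polynomial in $n$. We use instances of Theorem~\ref{thm:finite} with $\ell=3T$ and $q=\Theta(\log n)$. In each phase, one instance receives the updates and answers the queries while its successor is prepared.

We keep the items in a balanced search tree, which is frozen during the first half of a phase. In that half we list the items and load them into the new instance. This takes $O(\log n)$ direct work and at most one update of the new instance per real update. In the second half we apply all $T$ updates of the phase to the tree and to the new instance, two per real update. The new instance is then up to date and takes over.

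Each instance receives at most $3T$ updates, and they are determined by the update sequence alone. A real update causes at most three updates of instances and $O(\log n)$ other work. Both time bounds follow from Theorem~\ref{thm:finite}.
\end{proof}

\section{Dynamic Spanner for Every Stretch}\label{sec:sp}

\subsection{High-Level Overview}

The algorithm of~\cite{BFH21} repairs a hierarchy of clusterings. Each repair causes a constant expected number of updates on the next layer, and these factors multiply to $2^{O(k)}$.

We never repair a clustering. We build static spanners in which every edge stores a short \emph{route} between its endpoints. When an edge is deleted, the edges whose routes used it are treated as new insertions. This is cheap if each fixed edge lies on few routes in expectation. Insertions are handled by the logarithmic method, with a random offset that spreads the expected rebuilding cost evenly over time.

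\subsection{A Static Spanner with Small Expected Load}

Put $\beta=\lceil n^{1/k}\rceil$. Given a route for each edge, let $\load(f)$ be the number of routes that contain $f$.

\begin{lemma}\label{lem:static}
Given a set $F$ of edges, we can compute in expected time $O(k|F|)$ a subset $H\subseteq F$ with $|H|\le2kn\beta$, and a route for each $e\in F$, such that:
\begin{enumerate}
\item the route of $e$ is a walk in $H$ of length at most $2k-1$ between the endpoints of $e$;
\item each edge of $H$ is its own route;
\item $\EX\load(f)\le8k+1$ for every edge $f$.
\end{enumerate}
\end{lemma}

\paragraph{The Construction.}
There are rounds $i=0,\dots,k-1$. Round $i$ starts with a set $E_i$ of edges that have no route yet. Each vertex $v$ incident to $E_i$ has a \emph{center} $c_i(v)$ and a walk $W_i(v)$ of length $i$ in $H$ from $v$ to $c_i(v)$. Initially $E_0=F$ and $c_0(v)=v$.

If $i<k-1$, each center is \emph{marked} independently with probability $1/\beta$. In the last round no center is marked. Every vertex $u$ splits its incident edges $E_i(u)$ into \emph{groups} according to the center of the other endpoint. It sets $R=E_i(u)$ and repeats the following while $R$ is nonempty.
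\begin{enumerate}
\item Pick $uv'\in R$ uniformly at random and add it to $H$.
\item If $c_i(v')$ is marked, set $c_{i+1}(u)=c_i(v')$, let $W_{i+1}(u)$ be $uv'$ followed by $W_i(v')$, and stop.
\item Otherwise remove the group of $uv'$ from $R$. Give each edge $uv$ of this group the route formed by $uv'$, then $W_i(v')$, then $W_i(v)$ reversed.
\end{enumerate}
The set $E_{i+1}$ consists of the edges that neither endpoint removed. Their endpoints both stopped in line~2, so the next round is well defined. An edge removed by both endpoints keeps either of its routes. Routes from round $i$ have length $2i+1$, and $E_k=\emptyset$.

\begin{proof}[Proof of Lemma~\ref{lem:static}]
\emph{Time.} A vertex makes its picks by scanning a random permutation of $E_i(u)$ and skipping removed groups. Only vertices incident to $E_i$ are touched. Each round takes $O(|F|)$ expected time, and writing down the walks and routes takes $O(k|F|)$ in total.

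\emph{Size.} Each pick of $u$ meets a new center. So for $i<k-1$ the expected number of picks is at most $\beta$. In the last round it is at most the expected number of centers, which is at most $n/\beta^{k-1}\le\beta$. Hence $\EX|H|\le kn\beta$.

\emph{Load.} Fix $f$. Let $\psi_i(v)$ be $1$ if $W_i(v)$ contains $f$, and $0$ otherwise. Put
\[
\Psi_i=\sum_v|E_i(v)|\,\psi_i(v),
\]
and let $\Lambda_i$ count the routes containing $f$ that are created in round $i$. We claim that, conditioned on all earlier rounds,
\begin{equation}\label{eq:pot}
\EX\bigl[\Lambda_i/2+\Psi_{i+1}\bigr]\le\Psi_i+2 .
\end{equation}

Fix $u$. For $uv\in E_i(u)$ put $\chi(uv)=\psi_i(v)+\mathbf 1[uv=f]$, and extend $\chi$ additively to sets. Consider one pick, conditioned on the earlier picks of $u$ and their marks. No center represented in $R$ has been met by $u$. So the picked edge $uv'$ is uniform in $R$ and independent of whether its center is marked.

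If the center is unmarked, condition also on the group $g$ of $uv'$. At most $|g|\chi(uv')+\chi(g)$ of the new routes contain $f$. Since $uv'$ is uniform in $g$, this has expectation $2\chi(g)$. If the center is marked, then $u$ contributes at most $|R|\chi(uv')$ to $\Psi_{i+1}$, which has expectation $\chi(R)$.

The removed groups and the final set $R$ partition $E_i(u)$. Therefore $u$ contributes at most $\chi(E_i(u))$ to the left side of~\eqref{eq:pot}. Summing over $u$ proves the claim. Since $\Psi_0=\Psi_k=0$, summing~\eqref{eq:pot} over the rounds gives $\EX\load(f)\le4k$.

Finally, repeat the construction until $|H|\le2kn\beta$. Each attempt succeeds with probability at least $1/2$, so this at most doubles the bounds on expected time and load. Replacing the route of each edge of $H$ by the edge itself adds at most $1$ to any load.
\end{proof}

\subsection{The Dynamic Algorithm}

Let $L=\lceil2\log n\rceil$, and choose $\omega$ uniformly from $\{0,\dots,2^L-1\}$ at initialization. The \emph{height} of update $t$ is the largest $j\le L$ such that $2^j$ divides $t+\omega$.

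There are slots $0,\dots,L$. Each is empty or holds a \emph{block}: an output of Lemma~\ref{lem:static}, together with a list, for each edge of its set $H$, of the routes through that edge. Between updates, every edge of the graph is \emph{assigned} to exactly one block, recorded in an $n\times n$ table. An update of height $j$ is processed as follows.
\begin{enumerate}
\item An inserted edge becomes \emph{pending}. A deleted edge $f$ is removed from its block. Every other edge that is still assigned to this block and whose route contains $f$ is \emph{evicted} and becomes pending.
\item Let $F$ consist of the pending edges and the edges assigned to slots $0,\dots,j$. Discard the blocks in these slots. Build a block for $F$ with fresh randomness, place it in slot $j$, and assign all of $F$ to it.
\end{enumerate}
The spanner consists of the undeleted edges in the sets $H$ of the current blocks.

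\begin{proof}[Proof of Theorem~\ref{thm:sp-exp}]
An edge in the set $H$ of a block is its own route, so it is never evicted. Every edge assigned to a block therefore has a route whose edges are all still in the spanner. This gives stretch $2k-1$. The size is at most $2kn\beta(L+1)$.

Condition on $\omega$. The at most $L+1$ blocks present before update $t$ were then built at deterministic times. Suppose update $t$ deletes $f$. This edge is fixed in advance, and each block uses fresh randomness. So the expected load of $f$ in each block is at most $8k+1$. Let $N_t$ be the number of edges that become pending at update $t$. Then $\EX[N_t\mid\omega]=O(kL)$, and line~1 takes expected time $O(kL)$.

Suppose update $t$ has height $j<L$. Slots $0,\dots,j$ were empty just after update $t-2^j$, whose height exceeds $j$. (If $t\le2^j$, they were empty at the start.) Hence $|F|\le N$, where $N=\sum_{t-2^j<s\le t}N_s$. The inputs of the discarded blocks became pending in disjoint parts of the same time interval, so their total size is also at most $N$. Given $\omega$, line~2 thus takes expected time $O(k\cdot2^j\cdot kL)$.

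The same bound holds for $j=L$, since every input has at most $n^2\le2^L$ edges. Height $j$ has probability at most $2^{-j}$. Summing over $j$ gives $O(k^2L^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sp-whp}]
Apply Theorem~\ref{thm:main}, loading fresh copies by insertions. For each pair of vertices, count the copies whose spanner currently contains it. We output the pairs that have a positive count and are edges of the current graph. This costs constant time per change in a copy or in the graph. The edges of retired copies are withdrawn during the following phase, $O(\log n)$ per update.

The output contains the spanner of an up-to-date copy, so its stretch is $2k-1$. Even in the middle of an update, each of the $O(\log n)$ copies contributes at most $2kn\beta(L+1)$ edges.
\end{proof}

\section{Dynamic Maximal Matching in Constant Worst-Case Expected Time}\label{sec:mm}

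\subsection{The Random Greedy Matching}

On insertion, each edge $e$ receives an independent uniform \emph{rank} $\pi(e)\in(0,1)$. We think of ranks as times and treat them as real numbers until Section~\ref{sec:together}. The greedy matching $M(G)$ is obtained by scanning the edges in order of rank and taking each edge whose endpoints are both unmatched. It is maximal. Let $m(v)$ be the rank of the matching edge at $v$, or $\infty$ if there is none.

\paragraph{The Token Process.}
Let $\Gamma$ be a graph with a distinguished edge $a_0a_1$. Run the greedy algorithm on $\Gamma$ and on $\Gamma-a_0$ simultaneously, regarding $a_0$ as matched from the start in the second run. Call a vertex \emph{free} while it is unmatched in both runs. At any time, exactly one vertex is unmatched in just one run. We say that it holds the \emph{token}, which starts at $a_0$.

An edge between two free vertices is taken by both runs. An edge from the token holder to a free vertex is taken by one run and passes the token to that vertex. No other edge is taken.

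If $a_0a_1\in M(\Gamma)$, the token therefore follows a simple path $a_0,a_1,\dots,a_h$ with increasing ranks $t_i=\pi(a_{i-1}a_i)$. This path is the symmetric difference of the two matchings. For $1\le i\le h$, the two values of $m(a_i)$ are $t_i$ and $t_{i+1}$, where $t_{h+1}=\infty$. If $a_0a_1\notin M(\Gamma)$, we set $h=0$.

For $\lambda\ge1$ and $1\le i\le h$, let $D_i(\lambda)$ be the number of neighbors of $a_i$ outside $\{a_0,\dots,a_i\}$ that are still free at time $t_i/\lambda$. Put $D_i(\lambda)=0$ for $i>h$. Our algorithm will follow the token and spend about $D_i(\lambda)$ time at $a_i$. The main task is to prove the following bound, where $\theta=129/130$.

\begin{lemma}\label{lem:decay}
For every graph $\Gamma$ with independent uniform ranks, every edge $a_0a_1$, and all $i\ge1$ and $\lambda\ge1$, we have $\EX D_i(\lambda)\le\lambda^i\theta^{\lfloor i/3\rfloor}$.
\end{lemma}

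\subsection{The Algorithm}

Fix $\lambda=1+2^{-9}$, and note that $\lambda^3\theta<1$. Let $\level(r)$ be $r$ rounded down to ten significant binary digits, with $\level(\infty)=\infty$. Then $\level(r')\ge\level(r)$ implies $r'>r/\lambda$.

The \emph{key} of an edge $xy$ is the smaller of $\level(m(x))$ and $\level(m(y))$. Each vertex keeps its edges in doubly linked lists, one per key, together with a bit vector of the nonempty lists. An $n\times n$ table locates each edge in these lists.

For $r\le m(x)$, the procedure $\Scan(x,r)$ returns the edges at $x$ with key at least $\level(r)$. These are exactly the edges $xy$ with $\level(m(y))\ge\level(r)$. It takes constant time plus constant time per returned edge (see Section~\ref{sec:together}). When $m(x)$ changes from $r$ to $r'$, only the edges in $\Scan(x,\min\{r,r'\})$ can change key, and we refile them.

Two procedures repair the matching, updating mate pointers as they go.
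\begin{itemize}
\item $\Take(y,r)$: Let $z$ be the old mate of $y$, if any. Set $m(y)=r$. If $z$ exists, call $\Rematch(z)$.
\item $\Rematch(x)$: Let $r=m(x)$. Among the edges $xy$ in $\Scan(x,r)$ with $r<\pi(xy)<m(y)$, find the one of least rank. If there is none, set $m(x)=\infty$. Otherwise set $m(x)=\pi(xy)$ and call $\Take(y,\pi(xy))$, with $x$ becoming the mate of $y$.
\end{itemize}

To \emph{insert} $f=uv$, draw its rank $r$. If $r<\min\{m(u),m(v)\}$, call $\Take(u,r)$ and then $\Take(v,r)$, and make $u$ and $v$ mates. In either case, file $f$ afterwards.

To \emph{delete} $f=uv$, remove it from the lists. If it was matched, call $\Rematch(v)$ and then $\Rematch(u)$.

\subsection{Correctness and Cost of an Update}

\begin{lemma}\label{lem:cost}
The algorithm maintains the greedy matching, and each update takes expected time $O(1)$.
\end{lemma}

\begin{proof}
Let $G$ be the version of the graph that contains the updated edge $f=uv$. Since the adversary is oblivious, the ranks in $G$ are independent and uniform. We have $f\in M(G)$ exactly when $\pi(f)<\min\{m(u),m(v)\}$ in $M(G-f)$. If $f\notin M(G)$, then $M(G)=M(G-f)$ and the update takes constant time.

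Otherwise consider three states:
\[
S_0=M(G-f),\qquad S_1=M(G-u)\text{ with }m(u)=\pi(f),\qquad S_2=M(G).
\]
States $S_1$ and $S_2$ are the two runs of the token process on $\Gamma=G$ with $a_0=u$ and $a_1=v$. States $S_0$ and $S_1$ are the two runs on the graph $\Gamma$ obtained from $G-f$ by joining a new vertex $a_0$ to $a_1=u$ with an edge of rank $\pi(f)$. We show that each of the two calls made by the update performs one of these transitions: $S_0\to S_1\to S_2$ for an insertion, and the reverse for a deletion.

The first call of a transition is $\Take(a_1,t_1)$ if the new value of $m(a_1)$ is $t_1$. It is $\Rematch(a_1)$ if the old value is $t_1$. Inductively, the vertices $a_1,a_2,\dots$ receive their new values in this order. Indeed, $\Take(a_i,t_i)$ sets the correct value and calls $\Rematch$ on the old mate $a_{i+1}$, if it exists.

When $\Rematch(a_i)$ is called, $m(a_i)=t_i$. The earlier vertices of the path have values at most $t_i$ and are not candidates. All other vertices have their old values. The two runs agree on these other vertices until time $t_{i+1}$. So, up to that time, the test $\pi(a_iy)<m(y)$ says precisely that $y$ is free when the edge $a_iy$ comes up. The procedure thus finds $a_ia_{i+1}$, or nothing if $i=h$.

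The work at $a_i$ is proportional to one plus the size of $\Scan(a_i,t_i)$. This scan returns at most $i$ earlier path vertices. Any other vertex it returns has $m(y)>t_i/\lambda$ and is therefore free at time $t_i/\lambda$. A transition thus takes time
\[
O\Bigl(\sum_{i=1}^h\bigl(i+D_i(\lambda)\bigr)\Bigr).
\]
If $h\ge i+1$ then $D_i(1)\ge1$. By Lemma~\ref{lem:decay}, applied to each of the two graphs $\Gamma$, the expected time is
\[
O\Bigl(1+\sum_{i\ge1}(i+1+\lambda^i)\,\theta^{\lfloor i/3\rfloor}\Bigr)=O(1).\qedhere
\]
\end{proof}

\subsection{Bounding the Number of Scanned Edges}

We prove Lemma~\ref{lem:decay} in three steps. We first reduce to $\lambda=1$. We then identify $\EX D_i(1)$ with the probability that an auxiliary process makes $i$ moves. Finally we show that this process has a constant chance of ending within any three moves.

For a path $P$ and a vertex $y\notin P$, let $\tau_P(y)$ be the value of $m(y)$ in the greedy matching of the graph with the vertices of $P$ deleted. It depends only on the edges that do not meet $P$. We will assign \emph{deadlines} $\delta$ to the vertices of $P$, and we always put $\delta(y)=\tau_P(y)$ for $y\notin P$.

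\begin{lemma}\label{lem:scale}
$\EX D_i(\lambda)\le\lambda^i\,\EX D_i(1)$.
\end{lemma}

\begin{proof}
Fix a simple path $P=(a_0,\dots,a_i)$ whose edges have ranks $t_1<\dots<t_i$. Put $\delta(a_{j-1})=t_j$ for $1\le j\le i$, and $\delta(a_i)=t_i$. The token starts along $P$ if and only if every other edge $xy$ that meets $P$ has rank above $\min\{\delta(x),\delta(y)\}$. Indeed, until the first edge that violates this condition, the token follows $P$ and the outside vertices evolve as if $P$ were deleted. That first edge would divert the token or match a vertex of $P$ too early.

Fix a neighbor $y\notin P$ of $a_i$. It is counted by $D_i(\lambda)$ along $P$ exactly when the above condition holds and $\tau_P(y)>t_i/\lambda$. Now divide the $i$ ranks on $P$ by $\lambda$. This only lowers deadlines and leaves $\tau_P$ unchanged. It therefore maps the event for $\lambda$ into the corresponding event for $1$, and it scales volume by $\lambda^{-i}$. Summing over $P$ and $y$ proves the lemma.
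\end{proof}

\paragraph{The Head Process.}
The variable $D_i(1)$ depends only on the order of the ranks. So we may give each edge an independent Poisson clock of rate $1$ and use its first ring as its rank. Later rings have no effect on the token process.

The \emph{head process} uses the same clocks. It maintains an ordered pair (\emph{back}, \emph{front}) of adjacent vertices, initially $(a_0,a_1)$. All other vertices start free. Rings act as follows.
\begin{itemize}
\item If an edge between two free vertices rings, both are removed.
\item If an edge from the front to a free vertex $y$ rings, the head \emph{moves}: the back is removed, the front becomes the back, and $y$ becomes the front.
\item If an edge from the back to the front or to a free vertex rings, the process \emph{dies}.
\end{itemize}
Let $p_i$ be the probability of at least $i$ moves.

We use the multivariate Mecke equation~\cite[Chapter~4]{LP17}. For a Poisson process $\eta$ with intensity $\nu$ and a measurable $g\ge0$, it states that
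\[
\EX\sum_{\text{distinct }z_1,\dots,z_i\in\eta}g\bigl(z,\eta\setminus\{z_1,\dots,z_i\}\bigr)=\int\EX\,g(z,\eta)\,d\nu^{\otimes i}(z).
\]
In our setting, prescribed rings have density $1$, and the remaining rings again form independent Poisson clocks.

\begin{lemma}\label{lem:many}
$\EX D_i(1)=p_i$.
\end{lemma}

\begin{proof}
Fix a simple path $P=(a_0,\dots,a_{i+1})$ and times $t_1<\dots<t_i$. Put $\delta(a_{j-1})=t_j$ for $1\le j\le i$, and $\delta(a_i)=\delta(a_{i+1})=t_i$. Say that \emph{silence} holds if, apart from the rings prescribed below, no edge $xy$ that meets $P$ rings before $\min\{\delta(x),\delta(y)\}$. This includes the edges of $P$ itself. Given the clocks of the edges that do not meet $P$, silence has probability $e^{-\Phi}$, where
\begin{equation}\label{eq:phi}
\Phi=\sum_{xy\text{ meets }P}\min\{\delta(x),\delta(y)\}.
\end{equation}
The first-violation argument from Lemma~\ref{lem:scale} gives two equivalences.
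\begin{itemize}
\item The token visits $a_1,\dots,a_i$ at times $t_1,\dots,t_i$, with $a_{i+1}$ still free at time $t_i$, if and only if $a_{j-1}a_j$ rings at $t_j$ for each $1\le j\le i$ and silence holds.
\item The head makes its first $i$ moves along $P$ at times $t_1,\dots,t_i$ if and only if $a_ja_{j+1}$ rings at $t_j$ for each $1\le j\le i$ and silence holds.
\end{itemize}
By the Mecke equation, both $\EX D_i(1)$ and $p_i$ equal $\sum_P\int\EX e^{-\Phi}\,dt$.
\end{proof}

The idea of the next lemma is that a front which moves has typically been exposed to a constant expected number of rings. If the first two moves happen earlier, that same exposure occurs while the vertex is the back, where a ring kills the process.

\begin{lemma}\label{lem:three}
For every graph and every initial pair, $p_3\le\theta$.
\end{lemma}

\begin{proof}
Delete $a_0$ from the graph, so that the process cannot die before its first move. Let $p\ge p_3$ be the probability that this relaxed process makes three moves.

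Describe three moves by the path $P=(a_1,a_2,a_3,a_4)$, the times $t_1<t_2<t_3$, and the values $\tau_P$. As in Lemma~\ref{lem:many}, the distribution of these data on the event of three moves is a measure $\mu$ of total mass $p$. It has density $e^{-\Phi}$ with respect to counting measure on $P$, Lebesgue measure on the times, and the law of $\tau_P$. Here $\Phi$ is given by~\eqref{eq:phi}, with
\[
\delta(a_1)=t_2,\qquad\delta(a_2)=\delta(a_3)=\delta(a_4)=t_3 .
\]
Thus $\Phi$ is nondecreasing in $t_2$ and does not depend on $t_1$.

For $r<t_3$, let $d(r)$ be the number of neighbors $y\ne a_1$ of $a_2$ with $\delta(y)>r$. This function does not depend on $t_1$ or $t_2$. Put
\[
X=\int_{t_1}^{t_2}d(r)\,dr,\qquad Y=\int_{t_2}^{t_3}d(r)\,dr .
\]
We make three observations.

\emph{(i) $\mu(t_1\le t_2/4)\le1/4$.} The density does not depend on $t_1$. So given the other data, $t_1$ is uniform in $(0,t_2)$.

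\emph{(ii) $\mu(X\le1/4)\le1/4$.} Between the first two moves, $d(r)$ is the number of free neighbors of the front, which is the rate at which the head moves. The probability that the second move occurs before this rate has accumulated to more than $1/4$ is at most $1/4$.

\emph{(iii) $\int Y\,d\mu\le1-p$.} Modify the process further by removing the old front at the second move, instead of making it the back. This changes $\delta(a_2)$ from $t_3$ to $t_2$, which lowers $\Phi$ by exactly $Y$. The modified process thus makes three moves with probability $\int e^Y d\mu\le1$. Now use $e^Y\ge1+Y$.

By (i) and (ii), the set $\mathcal G=\{t_1>t_2/4,\ X>1/4\}$ has $\mu(\mathcal G)\ge p-1/2$. Apply to $\mathcal G$ the injective map
\[
(t_1,t_2,t_3)\mapsto(t_1/4,\;t_2/4,\;t_3),
\]
keeping $P$ and $\tau_P$ fixed. It scales volume by $1/16$ and does not decrease the density $e^{-\Phi}$. At the image point, the value of $Y$ is $\int_{t_2/4}^{t_3}d(r)\,dr\ge X>1/4$, because $t_2/4<t_1$. Hence
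\[
1-p\;\ge\;\int Y\,d\mu\;\ge\;\frac14\cdot\frac1{16}\Bigl(p-\frac12\Bigr),
\]
which gives $p\le129/130$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
At the time of any move, the future clocks are fresh by the strong Markov property. What follows is again a head process, on the graph induced by the back, the front and the free vertices. Lemma~\ref{lem:three} thus gives $p_{i+3}\le\theta p_i$, so $p_i\le\theta^{\lfloor i/3\rfloor}$. Now apply Lemmas~\ref{lem:scale} and~\ref{lem:many}.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

\begin{proof}[Proof of Theorems~\ref{thm:mm-exp} and~\ref{thm:mm-whp}]
We store only the first $8\lceil\log n\rceil$ bits of each rank and break ties by the names of the edges. There are then $O(\log n)$ levels, so each bit vector occupies $O(1)$ words. Computing a level and finding the next nonempty list take constant time, using precomputed tables for the most significant bit. This gives the claimed cost of $\Scan$.

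The algorithm always maintains the greedy matching for the resulting order, and an update never takes more than $O(n^2)$ time. Except with probability $O(n^{-4})$, the stored bits determine the order and the levels of the real ranks of all edges present during a given update. In that case the update runs exactly as analyzed in Lemma~\ref{lem:cost}. The exceptional event adds $O(n^{-2})$ to the expected time. This proves Theorem~\ref{thm:mm-exp}.

Theorem~\ref{thm:mm-whp} follows from Theorem~\ref{thm:main} with $\alpha=O(1)$, loading fresh copies by insertions.
\end{proof}

\section{Conclusion}

Among scheduling reductions, the overhead of passing from worst-case expected to high-probability worst-case time is $\Theta(\log n)$. Maximal matching has constant worst-case expected update time, and spanners of near-optimal size have polylogarithmic worst-case update time for every stretch.

Several questions remain open. Theorem~\ref{thm:lower} concerns scheduling reductions only, so it does not exclude $o(\log n)$ high-probability update time for maximal matching by a direct algorithm. We do not know whether the spanner bound of Theorem~\ref{thm:sp-exp} can be made polynomial in $k$ and independent of $n$. Finally, all our proofs rely on an oblivious adversary, and none of them addresses the adaptive setting.

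\end{document}
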